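# The Hamiltonian flow of the Loewner potential preserves SLE, CLE and Brownian loops

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the Hamiltonian flow of the multi-loop Loewner potential for the Weil–Petersson symplectic form. The flow is deterministic, acts by quasiconformal homeomorphisms of the plane, and exists for all time on finite and infinite systems of fractal loops.

We prove that this one flow preserves the $n$-loop $\mathrm{SLE}_\kappa$ measure for every $\kappa\in(0,4]$, every $n$, and every weighting by conformal field theory (CFT) partition functions. It also preserves the measure on $\mathrm{CLE}_\kappa$ carpets for $\kappa\in(8/3,4]$. Acting in all holes of a Brownian loop at once, it preserves the Brownian loop measure modulo time parametrization. Planar Brownian loops therefore have a continuous symmetry beyond conformal invariance.

## 1 Introduction

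### 1.1 Main results about the Hamiltonian flow

The Loewner potential $\mathcal H$ of a Jordan curve plays two roles. It is a Kähler potential for the Weil–Petersson metric [TT06, Wan19], and it is the Onsager–Machlup functional of the SLE loop measure [CW24]. Luo and Maibach [LM24] extended the second role to pairs of loops. They argued that the law of two interfaces in a CFT has formal density $e^{\frac c2\mathcal H}$, up to a function of the modulus that depends on the theory.

These roles suggest a mechanical system, with a symplectic phase space, a Hamiltonian and a Gibbs measure. A Gibbs measure should be invariant under the Hamiltonian flow. Here, however, the Hamiltonian is infinite on every sample, and the phase space has no volume measure. We show that the flow nevertheless exists and that the invariance holds, even for infinitely many loops.

Call a bounded open set $U\subset\mathbb C$ **admissible** if its components are simply connected and $\partial U$ has zero area. For $z\in U$, let $r_U(z)$ be the conformal radius at $z$ of the component containing $z$. Let $S_U$ be the Schwarzian derivative of a conformal map from that component onto the unit disk $\mathbb D$. Put
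$$
\nu_U=r_U^2\,\overline{S_U}\,\mathbf 1_U,\qquad 
\mathcal C\lambda(w)=\frac1\pi\int\frac{\lambda(z)}{w-z}\,dA(z).
$$
The Kraus–Nehari inequality says that $|\nu_U|\le6$.

For one or two smooth loops bounding $U$, a Beltrami differential $\lambda$ in $U$ changes the potential by $-\frac1{3\pi}\operatorname{Re}\int\lambda S_U\,dA$ [TT06, LM24]. So $\nu_U$ is a multiple of the Weil–Petersson gradient, and $i\nu_U$ is the same multiple of the Hamiltonian vector field. This motivates the equation
$$
\omega_t(w)=w+\int_0^t\mathcal C\big[i\nu_{\omega_s(U)}\big](\omega_s(w))\,ds,\qquad w\in\mathbb C, \tag{1.1}
$$
for a continuous family of homeomorphisms $\omega_t$ of $\mathbb C$. The proofs use only (1.1), and not this interpretation.

**Theorem 1.1.** *For every admissible $U$, Equation (1.1) has a unique solution, defined for all $t\in\mathbb R$. The map $\omega_t$ is $e^{12|t|}$-quasiconformal, conformal outside $\overline U$, and equal to $w+O(1/w)$ at infinity.*

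We apply the flow to three kinds of **configurations** $x$. Each carries a measure $M$ and a constant $c$, recalled in Appendix A.2. We write $c(\kappa)=(6-\kappa)(3\kappa-8)/(2\kappa)$.

- **(a)** An $n$-tuple of Jordan curves in $\mathbb C$ with disjoint closed interiors. Here $M$ is the $n$-loop $\mathrm{SLE}_\kappa$ measure, $\kappa\in(0,4]$, and $c=c(\kappa)$. For $n=2$ this is the measure of [LM24], with $\infty$ placed between the loops.
- **(b)** A carpet. Here $M$ is obtained by taking the outer boundary from the $\mathrm{SLE}_\kappa$ loop measure and sampling a $\mathrm{CLE}_\kappa$ inside it, $\kappa\in(8/3,4]$, and $c=c(\kappa)$.
- **(c)** An oriented loop modulo reparametrization. Here $M$ is the Brownian loop measure and $c=0$.

The **holes** of $x$ are the bounded components of $\mathbb C\setminus x$. Let $U(x)$ be their union. Solve (1.1) for $U(x)$ and set $\Phi_t(x)=\omega_t(x)$. By uniqueness, $\Phi_{t+s}=\Phi_t\circ\Phi_s$.

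**Theorem 1.2.** *In each of the cases (a), (b), (c), the measure $M$ is invariant under $\Phi_t$ for all $t\in\mathbb R$. In case (a), the same holds after multiplying $M$ by any nonnegative measurable function of the conformal type of the exterior of the loops.*

The flow does not depend on $\kappa$. The second sentence covers all the CFT weights considered in [LM24].

The last result shows that the flow really moves these objects. Let $\varpi$ be the equilibrium measure of $x$ and $\operatorname{cap}x$ its logarithmic capacity. Put $m_1=\int w\,d\varpi$ and $m_2=\frac12\int w^2\,d\varpi$. A dot denotes the derivative along $\Phi_t$ at $t=0$.

**Theorem 1.3.** *In case (a), the only configurations fixed by the flow are tuples of circles. In cases (b) and (c), and for a single SLE loop, the set $E=\{1\le\operatorname{cap}x\le2,\ |m_1|\le1\}$ is invariant, and*
$$
\int_E\overline{m_2}\,\dot m_2\,dM=-\frac{12\,i}{\pi(26-c)}\int_E\int_{U(x)}r_U^2\,dA\,dM\ \neq0 .
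$$

The proof of Theorem 1.2 has three steps.

1. In Section 2, we write (1.1) as a Lipschitz equation for the Beltrami coefficient. The constants do not depend on the number of holes or on their regularity.
2. In Section 3, we show that the vector field of a single hole is divergence free. The input is conformal restriction together with Schiffer's variation of the conformal radius.
3. In Section 4, we integrate this identity for one hole. We then recover the full flow by moving the holes one at a time, at random times.

We do not prove that the flow is ergodic, and we make no statement about the time parametrization of Brownian loops.

### 1.2 Motivation and earlier work

Kontsevich and Suhov [KS07] proposed to describe loop measures by the infinitesimal action of conformal maps. This was carried out by Chavez and Pickrell [CP14] for $\kappa=8/3$, using Schiffer variations. The general case is due to Baverez and Jego [BJ24] and to Gordina, Qian and Wang [GQW24], whose integration by parts formula we use. Baverez and Jego [BJ25] found that $c$ is replaced by $26-c$ when one passes to the welding homeomorphism. The same shift appears in Section 3, and it is the reason that the argument works for Brownian loops, where $c=0$.

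Fixed deformations are well understood. Composition with a fixed circle homeomorphism preserves the measure class of the SLE welding exactly when the homeomorphism is Weil–Petersson [FS25, Fan26]. The maps $\omega_t$ are different in kind: they depend on the sample, and they preserve the measure itself.

Two related dynamics are known for a single curve. Bridgeman, Bromberg, Vargas Pallete and Wang [BBVW23] studied the gradient flow of the Loewner energy on universal Teichmüller space. We take from them the use of the Nehari bound to obtain a flow for all time. Cai [Cai26a, Cai26b] constructed a Weil–Petersson diffusion that is reversible for SLE, and Proposition 3.4 is an identity of the type that expresses such reversibility. To our knowledge, no deterministic law-preserving flow of this kind was known for SLE, CLE or Brownian loops.

Invariance of Gibbs measures is a classical question for Hamiltonian partial differential equations [Bou94]. The use of the superposition principle for such questions follows Ammari, Farhat and Sohinger [AFS24].

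## 2 The flow

### 2.1 A Lipschitz estimate

Fix an admissible $U$. Write $\delta(z)=\operatorname{dist}(z,\partial U)$ and $B_s=\{|z|<s\}$. Let $X_U$ be the Banach space of functions $\beta$ on $U$, extended by zero, with norm
$$
\|\beta\|=\sup_{z_0\in U}\big\|\beta(z_0+\delta(z_0)\,\cdot\,)\big\|_{C^{1/2}(B_{1/2})}.
$$
For $\|\beta\|<1$, let $\omega^\beta=w+O(1/w)$ be the quasiconformal map with Beltrami coefficient $\beta$. Define
$$
\mathfrak F(\beta)=i\,(1-|\beta|^2)\,\frac{\overline{\partial\omega^\beta}}{\partial\omega^\beta}\;\nu_{\omega^\beta(U)}\circ\omega^\beta . \tag{2.1}
$$
This expression is unchanged if $\omega^\beta$ is followed by an affine map.

**Lemma 2.1.** *There are absolute constants $\rho,L>0$ such that $\mathfrak F$ is bounded by $L$ and $L$-Lipschitz on the ball of radius $\rho$ in $X_U$.*

*Proof.* Fix $z_0\in U$. By translating and scaling, assume $z_0=0$ and $\delta(z_0)=1$. Let $D$ be the component containing $0$. In (2.1), replace $\omega^\beta$ by the solution $F^\beta$ that fixes $0,1,\infty$. All constants below are absolute.

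By Appendix A.1, the map $\beta\mapsto F^\beta$ is holomorphic and bounded on $\{\|\beta\|<1/2\}$. This holds with values in $C^{1,1/2}(B_{0.6})$, and with values in $C^0(K)$ for any fixed compact $K$. By Cauchy's estimate it is Lipschitz on a smaller ball.

Since $F^0$ is the identity, we can choose $\rho$ so that, for $\|\beta\|\le\rho$,
$$
|\partial F^\beta|\ge\tfrac12\ \text{ on }B_{1/2},\qquad F^\beta(B_{1/2})\subset B_{0.6},\qquad F^\beta(D)\supset B_{0.9}.
$$
The factor $(1-|\beta|^2)\overline{\partial F^\beta}/\partial F^\beta$ is then bounded and Lipschitz in $\beta$, with values in $C^{1/2}(B_{1/2})$.

It remains to treat $\nu$. Let $f^\beta:\mathbb D\to F^\beta(D)$ be a Riemann map fixing $0$. Its derivative at $0$ is bounded above and below. Take two coefficients $\beta,\beta'$ and put $k=\|\beta-\beta'\|$.

The map $\eta=F^{\beta'}\circ(F^\beta)^{-1}$ has Beltrami coefficient $O(k)$ and is within $O(k)$ of the identity on compact sets. Hence $(f^{\beta'})^{-1}\circ\eta\circ f^\beta$ is a self-map of $\mathbb D$ that fixes $0$ and has Beltrami coefficient $O(k)$. It is therefore within $O(k)$ of a rotation. Absorb this rotation into $f^{\beta'}$. Koebe's distortion theorem now gives $f^{\beta'}-f^\beta=O(k)$ on compact subsets of $\mathbb D$.

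The inverse maps consequently differ by $O(k)$ on $B_{0.8}$, and so do their derivatives on $B_{0.7}$. If $\varphi$ is the inverse map, then $r=(1-|\varphi|^2)/|\varphi'|$ and $S$ is the Schwarzian of $\varphi$. So $\nu_{F^\beta(U)}$ is bounded and Lipschitz in $\beta$, with values in $C^2(B_{0.6})$. Composing with $F^\beta$ finishes the proof. ∎

### 2.2 Existence and uniqueness

A solution of (1.1) is the flow of the vector field $v_t=\mathcal C[i\nu_{\omega_t(U)}]$, which satisfies $|\bar\partial v_t|\le6$. By Reimann's theorem, $\omega_t$ is $e^{12|t|}$-quasiconformal. It is holomorphic outside $\overline U$ and equals $w+O(1/w)$ at infinity. Since $\partial U$ has zero area, $\omega_t=\omega^{\beta_t}$ for a coefficient $\beta_t$ that vanishes almost everywhere outside $U$.

**Lemma 2.2.** *There are absolute constants $t_0,C>0$ such that every solution satisfies $\|\beta_t\|\le C|t|$ for $|t|\le t_0$. Moreover, $\partial_t\beta_t=\mathfrak F(\beta_t)$ pointwise in $U$.*

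*Proof.* Fix $z_0\in U$. Put $z_t=\omega_t(z_0)$ and $\delta_t=\operatorname{dist}(z_t,\partial\omega_t(U))$.

We first claim that
$$
|\nabla^2v_t|\le C/\delta_t\quad\text{on }B(z_t,0.9\,\delta_t).
$$
To see this, split $\nu_{\omega_t(U)}$ by a smooth cutoff at scale $\delta_t$. The near part is smooth at that scale, with absolute bounds, by Koebe's and Cauchy's estimates. The far part contributes at most $C\int_{|u|>\delta_t/100}|u|^{-3}dA(u)$.

On this ball, $Dv_t$ therefore equals multiplication by the complex number $\partial v_t(z_t)$, up to an error $O(1)$.

For small $t_0$, the map $\omega_t$ is close to affine at the scale $\delta_0$ around $z_0$, because its dilatation is close to one. So it sends $B(z_0,\delta_0/2)$ into $B(z_t,0.9\,\delta_t)$, onto a set of diameter comparable to $\delta_t$.

Put $a_t=\exp\int_0^t\partial v_s(z_s)\,ds$. The first variation equation of the flow gives $D\omega_t=a_t(I+O(t))$ on $B(z_0,\delta_0/2)$. In particular, $|a_t|\delta_0$ is comparable to $\delta_t$. The second variation equation then gives
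$$
|D^2\omega_t|\le C|a_t|\,\Big|\int_0^t\frac{|a_s|}{\delta_s}\,ds\Big|\le C|a_t|\,\frac{|t|}{\delta_0}.
$$
The bound on $\beta_t=\bar\partial\omega_t/\partial\omega_t$ follows. The differential equation is the chain rule for Beltrami coefficients. ∎

*Proof of Theorem 1.1.* By Lemma 2.1 and Picard's theorem, $\partial_t\beta=\mathfrak F(\beta)$ with $\beta_0=0$ has a solution in $X_U$ on a time interval of absolute length. By the Ahlfors–Bers variation formula, $\omega^{\beta_t}$ solves (1.1). Lemmas 2.1 and 2.2 and Gronwall's inequality show that it is the only solution on such an interval. The set $\omega_t(U)$ is again admissible, so we can iterate. ∎

The Picard iterates depend measurably on $U$, so $\Phi_t$ is measurable. Expression (2.1) is also unchanged by Möbius maps with pole outside the closure of $\omega^\beta(U)$. The normalization at infinity thus only selects a representative of a flow defined modulo Möbius maps.

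## 3 Schiffer variations

From now on, configurations have zero area, their holes are Jordan domains, and only finitely many holes exceed any given positive diameter. These properties hold $M$-almost everywhere and are preserved by quasiconformal maps. We write $|D|$ for area and drop the subscripts of $r$, $S$ and $\nu$ when the domain is clear.

### 3.1 Measures with a central charge

A **marked configuration** is a pair $(x,D)$, where $D$ is a hole of $x$. Let $\widehat M$ be $M$ times the counting measure on holes. Write
$$
g(\zeta)=R\zeta+b_0+b_1\zeta^{-1}+\cdots,\qquad R>0,
$$
for the conformal map from $\{|\zeta|>1\}$ onto the exterior of $D$, extended to the boundary.

The **exterior data** of $(x,D)$ are $e=(R,b_0,g^{-1}(x))$. The pair $(D,e)$ determines $(x,D)$. A map that is conformal outside $\overline D$ and equal to $w+O(1/w)$ at infinity leaves $e$ unchanged.

A set $E$ of exterior data is **tame** if $R$ and $b_0$ are bounded on it and $\int_E|D|\,d\widehat M<\infty$.

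For $z\in D$ and small $\varepsilon\in\mathbb C$, the Schiffer variation
$$
\sigma_{z,\varepsilon}(w)=w+\frac{\varepsilon}{w-z}
$$
is conformal outside the disk of radius $|\varepsilon|^{1/2}$ around $z$. It sends $(x,D)$ to a marked configuration with the same exterior data. Let $A_zG$ and $\bar A_zG$ be the derivatives of a function $G$ along this variation in $\varepsilon$ and $\bar\varepsilon$, at $\varepsilon=0$.

**Definition 3.1.** The measure $M$ **has central charge $c$** if countably many tame sets exhaust $\widehat M$ and, for every $z\in\mathbb C$,
$$
\int A_zG\,d\widehat M=\frac c{12}\int S(z)\,G\,d\widehat M. \tag{3.1}
$$
Here $G$ is any bounded measurable function that vanishes outside $E\cap\{z\in D,\ r(z)\ge a\}$, for some tame $E$ and $a>0$. We also require $G$ to be $C^1$ along $\sigma_{z,\varepsilon}$, with uniformly bounded derivative for small $\varepsilon$.

Such a $G$ is supported on a set of finite measure, because $|D|\ge\pi r(z)^2$.

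**Lemma 3.2.** *The measures in (a), (b), (c) have the central charges listed in Section 1.1.*

*Proof.* In case (c), conformal invariance of the Brownian loop measure shows that the integral of $G\circ\sigma_{z,\varepsilon}$ does not depend on small $\varepsilon$. This gives (3.1) with $c=0$. The sets $\{1/k\le\operatorname{cap}x\le k,\ |m_1|\le k\}$ are determined by $e$. They are tame, because they have finite $M$-measure and the total area of the holes is bounded on them.

For the SLE loop measure $\mu$, identity (3.1) is (A.1). The sets $\{1/k\le R\le k,\ |b_0|\le k\}$ are tame by Fubini's theorem, since the loops around a given point with $1/k\le R\le k$ have finite mass.

In cases (a) and (b), the law of $(\partial D,g^{-1}(x))$ under $\widehat M$ is a product of $\mu$ and a $\sigma$-finite measure; see Appendix A.2. The variation acts only on the first factor, so both claims follow from those for $\mu$. ∎

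### 3.2 The divergence of the Hamiltonian vector field

Put $\ell=\log r^2$.

**Lemma 3.3.** *For $z_0\in D$, the function $z\mapsto A_z\ell(z_0)$ is holomorphic in $D$. Its $L^1(D)$ norm is bounded in terms of a lower bound on $r(z_0)$ and an upper bound on $\operatorname{diam}D$. On the diagonal,*
$$
A_z\ell(z)=\frac{13}6\,S(z)+\frac32\big(\partial^2\ell+(\partial\ell)^2\big)(z). \tag{3.2}
$$

*Proof.* Let $\varphi:D\to\mathbb D$ be conformal with $\varphi(z_0)=0$. The Hadamard–Schiffer variation formula [Sch46] reads
$$
A_z\ell(z_0)=\frac1{2\pi i}\oint\Big(\frac{\varphi'(w)}{\varphi(w)}\Big)^2\frac{dw}{w-z},
$$
where the contour lies in $D$ and surrounds $z$ and $z_0$. This is holomorphic in $z$.

Write $\varphi(z_0+u)=\varphi'(z_0)(u+\alpha_2u^2+\alpha_3u^3+\cdots)$. Then
$$
(\varphi'/\varphi)^2=u^{-2}+2\alpha_2u^{-1}+(4\alpha_3-\alpha_2^2)+O(u).
$$
So $A_z\ell(z_0)$ is $(\varphi'/\varphi)^2(z)$ minus its polar part at $z_0$. Away from $z_0$, the $L^1$ bound follows from $\int_D|\varphi'|^2dA=\pi$. Near $z_0$ it follows from the maximum principle.

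At $z=z_0$ the value is $4\alpha_3-\alpha_2^2$. Differentiating $r=(1-|\varphi|^2)/|\varphi'|$ at $z_0$ gives $\partial\ell=-2\alpha_2$ and $\partial^2\ell=4\alpha_2^2-6\alpha_3$. Also $S=6(\alpha_3-\alpha_2^2)$. The right side of (3.2) is therefore
$$
13(\alpha_3-\alpha_2^2)+\tfrac32(8\alpha_2^2-6\alpha_3)=4\alpha_3-\alpha_2^2. \qquad\blacksquare
$$

Call a bounded real function $F$ of marked configurations **regular** if it vanishes outside a tame set and has the following two properties.

1. It is smooth along holomorphic families of maps $w+O(1/w)$ that are conformal outside a compact subset of $D$. Along $\sigma_{z,\varepsilon}\circ\sigma_{z,\varepsilon'}$, its first two derivatives are uniformly bounded on each set $\{r(z)\ge a\}$.
2. The function $q_F(z)=A_zF$ is holomorphic in $D$, and $\int\!\int_D|q_F|\,dA\,d\widehat M<\infty$.

For such $F$, the quantity $\bar A_zA_zF$ is real. Indeed, $\sigma_{z,\varepsilon}\circ\sigma_{z,\varepsilon'}$ and $\sigma_{z,\varepsilon'}\circ\sigma_{z,\varepsilon}$ differ by $\varepsilon\varepsilon'$ times a holomorphic family of vector fields. This does not affect mixed holomorphic and antiholomorphic second derivatives at the origin. Hence $A_z$ and $\bar A_z$ commute on $F$.

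Fix a smooth function $\chi$ with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put $\psi_\delta=r^2\chi(r/\delta)$ on $D$ and $\psi_\delta=0$ elsewhere.

**Proposition 3.4.** *If $M$ has central charge $c\ne26$ and $F$ is regular, then*
$$
\int\!\!\int_D\nu\,q_F\,dA\,d\widehat M=-\frac{12}{26-c}\,\lim_{\delta\to0}\int\!\!\int_D\psi_\delta(z)\,\bar A_zA_zF\,dA(z)\,d\widehat M. \tag{3.3}
$$
*In particular, the left side is real.*

*Proof.* Apply the complex conjugate of (3.1) to $G=\psi_\delta(z)A_zF$ and integrate over $z$. This gives
$$
\int\!\!\int_D\psi_\delta\,\bar A_zA_zF\,dA\,d\widehat M=\int\!\!\int_D\Big(\frac c{12}\,\psi_\delta\overline S-\bar A_z\psi_\delta(z)\Big)q_F\,dA\,d\widehat M. \tag{3.4}
$$
Write $\psi_\delta=\Xi(\ell)$. By (3.2) and the chain rule,
$$
\bar A_z\psi_\delta(z)=\frac{13}6\,\Xi'\,\overline S+\frac32\,\bar\partial^2\psi_\delta+\frac32(\Xi'-\Xi'')(\bar\partial\ell)^2 .
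$$
Outside the layer $\{\delta\le r\le2\delta\}$ we have $\Xi=\Xi'=\Xi''$. Inside the layer these three functions are $O(\delta^2)$, while $|S|$ and $|\partial\ell|^2$ are $O(\delta^{-2})$ by the Nehari and Koebe bounds. Hence
$$
\bar A_z\psi_\delta(z)=\frac{26}{12}\,\psi_\delta\overline S+\frac32\,\bar\partial^2\psi_\delta+O(1)\,\mathbf 1_{\{\delta\le r\le2\delta\}} .
$$
The function $\psi_\delta$ has compact support in $D$ and $q_F$ is holomorphic, so $\int_Dq_F\,\bar\partial^2\psi_\delta\,dA=0$. Substitute this into (3.4) and let $\delta\to0$. By dominated convergence, the right side tends to $\frac{c-26}{12}\int\!\int_D\nu\,q_F\,dA\,d\widehat M$. ∎

The vector field $\mathcal C[i\nu_D]$ is a superposition of Schiffer variations. Accordingly, define
$$
XF=\frac2\pi\operatorname{Re}\int_Di\nu\,q_F\,dA .
$$
Proposition 3.4 says that
$$
\int XF\,d\widehat M=0\qquad\text{for every regular }F. \tag{3.5}
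$$

## 4 Invariance

### 4.1 Moving one hole

Let $\Phi^D_t$ be the flow on marked configurations obtained by solving (1.1) with $U=D$ and applying $\omega_t$ to all of $x$. It preserves the exterior data. We write $\Phi_tD$ for the image of the hole.

**Proposition 4.1.** *If $M$ has central charge $c\neq26$, then $\Phi^D_t$ preserves $\widehat M$.*

*Proof.* Let $E$ be a tame set on which $R$ is bounded below, and let $m$ be the law of $D$ under $\widehat M$ restricted to $E$. Since $(D,e)$ determines the marked configuration, it suffices to show that every such $m$ is invariant. We only know that $Q=|D|\,m$ is finite, so we work with a time change.

*Step 1: coordinates.* Let $(z_j)$ be dense in $\mathbb C$. Let $(\chi_l)$ be nonnegative functions in $C_c^\infty(0,\infty)$ whose positivity sets cover $(0,\infty)$. Put $y_{jl}=\chi_l(r(z_j))$ if $z_j\in D$, and $y_{jl}=0$ otherwise. We embed the domains $D$ in $\mathbb R^{\mathbb N}$ by the bounded coordinates
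$$
R,\qquad \operatorname{Re}b_k,\ \operatorname{Im}b_k\quad(k\ge0),\qquad y_{jl}.
$$
The Laurent coefficients already determine $D$. The $y_{jl}$ serve only to control its area.

Every smooth real function of finitely many coordinates, multiplied by $\mathbf 1_E$, is regular. For the Laurent coefficients this follows from $A_zg(\zeta)=1/(g(\zeta)-z)$, whose coefficients are polynomials in $z$. For $y_{jl}$ it follows from Lemma 3.3 and Appendix A.1, because $|D|$ is bounded below where $y_{jl}\ne0$.

By (3.5), the finite measure $Q$ is a stationary solution of the continuity equation for the vector field $Y=X/|D|$. Each component of $Y$ is $Q$-integrable. Fix $T>0$. The superposition principle (Appendix A.3) gives a measure on integral curves $\xi:[0,T]\to\mathbb R^{\mathbb N}$ of $Y$ whose marginal at every time is $Q$.

*Step 2: the integral curves follow the flow.* Let $\Psi_s$ be the time change of $\Phi_t$ defined by
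$$
\Psi_sD=\Phi_tD\quad\text{when}\quad s=\int_0^t|\Phi_uD|\,du .
$$
It is defined on an interval $(-s_-(D),s_+(D))$.

For almost every curve $\xi$, the point $\xi(s)$ represents a domain $D_s$ at $s=0$ and at almost every $s$. Put $t(s)=\int_0^sdu/|D_u|$, and let $s_1$ be the supremum of the times at which $t(s)$ is finite.

For $s<s_1$, use $t$ as the time variable. The equations for the Laurent coefficients then say that
$$
\partial_tg_t(\zeta)=\mathcal C[i\nu_{D_t}](g_t(\zeta)),\qquad|\zeta|>1 .
$$
This vector field is log-Lipschitz, uniformly in $t$. So $g_t=\omega_t\circ g_0$, where $\omega_t$ is its flow. Hence $D_t=\omega_t(D_0)$, and $\omega_t$ solves (1.1). By Theorem 1.1, $\xi(s)$ represents $\Psi_sD_0$ for $s<s_1$.

Suppose that $s_1<\min(T,s_+(D_0))$. Some coordinate $y_{jl}$ is positive at $\Psi_{s_1}D_0$. By continuity, this coordinate of $\xi(s)$ is bounded below for $s$ near $s_1$. Then $|D_s|$ is bounded below near $s_1$, which contradicts the definition of $s_1$.

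Since $T$ is arbitrary, for every $s>0$ the image of $Q|_{\{s<s_+\}}$ under $\Psi_s$ is at most $Q$. The same argument applies to $-Y$. The maps $\Psi_s$ and $\Psi_{-s}$ are mutually inverse between $\{s<s_+\}$ and $\{s<s_-\}$. Therefore $\Psi_s$ maps $Q|_{\{s<s_+\}}$ exactly onto $Q|_{\{s<s_-\}}$.

*Step 3: undoing the time change.* Let $t_\pm(D,s)>0$ be defined by $\Psi_{\pm s}D=\Phi_{\pm t_\pm}D$. For measurable $k,G\ge0$, Step 2 gives
$$
\begin{aligned}
\int_0^\infty k(t)\int G(\Phi_tD)\,dm\,dt
&=\int_0^\infty\!\int_{\{s<s_+\}}\frac{k(t_+(D,s))\,G(\Psi_sD)}{|D|\,|\Psi_sD|}\,dQ\,ds\\
&=\int_0^\infty\!\int_{\{s<s_-\}}\frac{k(t_-(D,s))\,G(D)}{|\Psi_{-s}D|\,|D|}\,dQ\,ds\\
&=\int_0^\infty k(t)\,dt\int G\,dm .
\end{aligned}
$$
Since $m$ is $\sigma$-finite, it is invariant under $\Phi_t$ for almost every $t>0$. The set of such times lies in a subgroup of $\mathbb R$ consisting of invariant times, and this subgroup must be all of $\mathbb R$. ∎

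### 4.2 Moving all holes

**Theorem 4.2.** *Let $M$ be a locally finite measure on one of the three spaces of configurations. If $M$ has central charge $c\ne26$, then $\Phi_t$ preserves $M$.*

*Proof.* Fix $T>0$ and $\varepsilon,\tau>0$. Consider the jump process $(x_t)$ in which each hole $D$ with $R(D)>\varepsilon$ is selected at rate $1/\tau$, and the configuration is then moved by $\Phi^D_\tau$. The process is killed if it explodes.

*Step 1: the process does not increase $M$.* Let $J$ be the jump kernel and $\Lambda(x)<\infty$ the total rate. The move $\Phi_\tau^D$ preserves $R(D)$, so Proposition 4.1 gives $MJ=\Lambda M$.

Start the process from $M$. Let $p^k_t$ be its distribution at time $t$, on the event that at most $k$ jumps have occurred. Decomposing at the last jump gives
$$
p_t^{k+1}=e^{-\Lambda t}M+\int_0^te^{-\Lambda(t-s)}\,(p^k_sJ)\,ds .
$$
By induction, $p_t^k\le M$ for every $k$. Hence, for every Borel set $O$,
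$$
\int\mathbb P_x(x_T\in O)\,dM(x)\le M(O). \tag{4.1}
$$

*Step 2: the limit $\tau\to0$.* Fix $x$, with holes $D_1,D_2,\dots$ and $U=U(x)$. Let $\mathcal K$ be the set of $e^{12(T+1)}$-quasiconformal maps $w+O(1/w)$ that are conformal outside $\overline U$. It is compact for uniform convergence. By equicontinuity, there is a finite set $I$ such that $R(\omega D_j)\le\varepsilon$ for all $j\notin I$ and all $\omega\in\mathcal K$.

Give each hole an independent Poisson clock $N_j$ of rate $1/\tau$. As $\tau\to0$, we have $\tau N_j(t)\to t$ in probability, uniformly for $j\in I$ and $t\le T$.

The dilatation of the accumulated homeomorphism on $D_j$ changes only when the $j$-th hole is moved, and then by a factor at most $e^{12\tau}$. So, with probability tending to one, the accumulated map stays in $\mathcal K$ up to time $T$, and only holes in $I$ are moved.

The map $V_j(\omega)=\mathcal C[i\nu_{\omega D_j}]\circ\omega$ is continuous on $\mathcal K$ for the uniform norm, by Carathéodory's convergence theorem and dominated convergence. A move of the $j$-th hole therefore changes $\omega$ by $\tau V_j(\omega)+o(\tau)$, uniformly on $\mathcal K$.

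By the Arzelà–Ascoli theorem, the distance from the accumulated path to the set of solutions in $\mathcal K$ of
$$
\omega_t=\mathrm{id}+\int_0^t\sum_j\theta_j(s)\,V_j(\omega_s)\,ds \tag{4.2}
$$
tends to zero in probability. Here the $\theta_j$ are measurable functions with values in $[0,1]$, and $\theta_j(s)=1$ whenever $R(\omega_sD_j)>\varepsilon$.

*Step 3: the limit $\varepsilon\to0$.* For each $j$, the quantity $R(\omega D_j)$ is bounded below on $\mathcal K$. So $\theta_j\equiv1$ for all small $\varepsilon$.

The area of $\omega(\bigcup_{j>n}D_j)$ tends to zero as $n\to\infty$, uniformly on $\mathcal K$. Moreover, $|\mathcal C\lambda|\le C\|\lambda\|_\infty|\{\lambda\neq0\}|^{1/2}$. Thus the tails of the sum in (4.2) are uniformly small.

It follows that every subsequential limit of solutions of (4.2), as $\varepsilon\to0$, solves (1.1). By uniqueness in Theorem 1.1, these solutions converge to the solution of (1.1).

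Consequently, if $O$ is open and $\Phi_T(x)\in O$, then
$$
\liminf_{\varepsilon\to0}\ \liminf_{\tau\to0}\ \mathbb P_x(x_T\in O)=1 .
$$
Fatou's lemma and (4.1) give $M(\Phi_T^{-1}O)\le M(O)$. A locally finite measure on a separable metric space is outer regular, so the inequality holds for all Borel sets. The same argument applies to $\Phi_{-T}$, and equality follows. ∎

*Proof of Theorem 1.2.* Combine Lemma 3.2 and Theorem 4.2. In case (a), $\omega_t$ is conformal on the exterior of the loops. Any function of the conformal type of the exterior is therefore conserved. ∎

**Remark 4.3.** In case (c), one may multiply $\nu$ in each hole by a function $\theta$ of the winding number of the loop around that hole, where $\theta:\mathbb Z\to[-1,1]$ is arbitrary. The winding number is a function of the exterior data and is preserved by all the moves above. The proofs are unchanged, with $\Phi^D_{\theta\tau}$ in place of $\Phi^D_\tau$. Each of these flows thus preserves the Brownian loop measure.

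### 4.3 The flow is nontrivial

*Proof of Theorem 1.3.* Tuples of circles have $\nu=0$ and are fixed. Conversely, suppose that a finite tuple is fixed. Then $\omega_t$ is a conformal automorphism of the exterior that is tangent to the identity at infinity, so it is the identity there. Hence $\sum_j\mathcal C\nu_{D_j}=0$ on the exterior.

Each summand, restricted to the exterior of its own hole, then extends to an entire function vanishing at infinity. So it vanishes there, which means that $\int_{D_j}\nu\,q\,dA=0$ for all polynomials $q$. Polynomials are dense among the integrable holomorphic functions on a Jordan domain. A harmonic Beltrami differential that annihilates all these functions is zero (Appendix A.1). So $S_{D_j}=0$, and $D_j$ is a disk.

For the second statement, the Green function of $x$ with pole at infinity has the expansion
$$
\log|w|-\log\operatorname{cap}x-\operatorname{Re}\big(m_1w^{-1}+m_2w^{-2}\big)+O(|w|^{-3}).
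$$
A map $w+\alpha/w+O(w^{-2})$ that is conformal on the unbounded component therefore preserves $\operatorname{cap}x$ and $m_1$, and adds $\alpha$ to $m_2$. In particular, $E$ is invariant and
$$
\dot m_2=\frac i\pi\int_{U(x)}\nu\,dA .
$$

The set $E$ is determined by the exterior data of any hole, and it is tame. In case (b), tameness holds because the total area of the holes is at most the area enclosed by the outer loop.

The function $F=\mathbf 1_E|m_2|^2$ is regular, with $q_F=\mathbf 1_E\,\overline{m_2}$ and $\bar A_zA_zF=\mathbf 1_E$. Proposition 3.4 and monotone convergence now give the stated formula. ∎

## A Background

### A.1 Quasiconformal maps

We use the following classical facts; see [AB60, AIM09].

- Normalized solutions of the Beltrami equation depend holomorphically on the coefficient. For a $C^1$ path $\beta_t$ in the unit ball of $L^\infty$, with common bounded support, $\partial_t\omega^{\beta_t}=(\mathcal C\lambda_t)\circ\omega^{\beta_t}$, where
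$$\lambda_t\circ\omega=\frac{\partial_t\beta_t}{1-|\beta_t|^2}\,\frac{\partial\omega}{\overline{\partial\omega}}.$$
- Solutions normalized as self-maps of $\mathbb D$ depend real-analytically on the coefficient, with uniform bounds. Hence so do the Riemann maps of quasiconformal images of a domain. A self-map of $\mathbb D$ that fixes $0$ and has coefficient $O(k)$ is within $O(k)$ of a rotation.
- A $C^{1/2}$ coefficient gives interior $C^{1,1/2}$ estimates for the solution (Schauder estimates).
- Normalized $K$-quasiconformal maps form a compact family and are uniformly absolutely continuous with respect to area.
- If $|\lambda_t|\le k$ and the supports stay bounded, then $\mathcal C\lambda_t$ is uniformly log-Lipschitz. Its flow is unique and $e^{2k|t|}$-quasiconformal [Rei76].

In Section 4.3 we also use Farrell's theorem on the density of polynomials [Far34]. Bers' duality theorem [Gar87] gives the other fact used there: if $S$ is holomorphic, $r^2S$ is bounded, and $\int_Dr^2\overline S\,q\,dA=0$ for all integrable holomorphic $q$, then $S=0$.

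### A.2 Loop measures

Loops carry the uniform metric modulo reparametrization. Carpets carry the Hausdorff metric together with this metric on their outer loop. The three measures below are locally finite in these metrics.

**One-loop SLE.** The measure $\mu$ of Zhan [Zha21] is Möbius invariant. The loops surrounding a given point with capacity in $[1/k,k]$ have finite mass [BJ24, ACSW24]. Let $\Lambda^*$ be the normalized Brownian loop measure of [FL13]. The measures
$$
\mathbf 1_{\{\gamma\subset\Omega\}}\,e^{\frac c2\Lambda^*(\gamma,\widehat{\mathbb C}\setminus\Omega)}\,\mu(d\gamma)
$$
are conformally invariant in the domain $\Omega$.

Let $\Omega$ be the complement of a small closed disk around a point $z$ inside $\gamma$. By [GQW24, Proposition 3.1], the function
$$
\varepsilon\mapsto\Lambda^*\big(\sigma_{z,\varepsilon}\gamma,\ \widehat{\mathbb C}\setminus\sigma_{z,\varepsilon}\Omega\big)
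$$
has differential $\frac13\operatorname{Re}(\varepsilon S(z))$ at $0$, for every Jordan curve $\gamma$. The same formula at nearby $\varepsilon$, together with the Nehari bound, makes this function uniformly Lipschitz on $\{r(z)\ge a\}$. We may therefore differentiate the conformal invariance identity under the integral. For test functions as in Definition 3.1, this gives
$$
\int A_zG\,d\mu=\frac c{12}\int S(z)\,G\,d\mu. \tag{A.1}
$$

**Multi-loop SLE.** On tuples with disjoint closed interiors, set
$$
M=\exp\Big(\frac c2\sum_{j=2}^n\Lambda^*(\gamma_j,\gamma_1\cup\dots\cup\gamma_{j-1})\Big)\,\mu^{\otimes n}.
$$
The sum is the renormalized Brownian loop integral of $(N-1)_+$, where $N$ is the number of curves hit. So $M$ is symmetric.

Split off the terms $\Lambda^*(\gamma_j,\gamma_1)$. What remains involves only Brownian loops in the exterior of $\gamma_1$. Hence, given $\gamma_1$, the other loops follow a conformally invariant measure in that exterior. For $n=2$ this is the cascade relation of [LM24], and it is the product structure used in Lemma 3.2.

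**CLE carpets.** CLE carpets have zero area, and their holes are Jordan domains with diameters tending to zero [SW12]. The nested $\mathrm{CLE}_\kappa$ on the sphere is Möbius invariant [KW16], and its loop intensity is a multiple of $\mu$ [ACSW24, Theorem 1.1]. Given a loop chosen from this intensity, its interior contains a nested CLE [KW16]. By inversion, so does its exterior.

Up to a constant, $M$ is the intensity of the carpets of this ensemble. Every loop bounds a hole in exactly one carpet, and that carpet is the first generation of the CLE in the exterior of the loop. This gives the product structure in case (b).

**Brownian loops.** The Brownian loop measure is invariant under conformal maps between domains [LW04]. Loops in a bounded set with diameter at least $\varepsilon$ have finite mass. Almost every loop has zero area, and its holes are Jordan domains [BL90, Wer08]. Their diameters tend to zero because the trace is locally connected.

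### A.3 The superposition principle

We use the following case of [AT14, Theorem 7.1]. Let $Q$ be a finite Borel measure on $\mathbb R^{\mathbb N}$, and let $Y=(Y^j)$ be a Borel vector field with $Y^j\in L^1(Q)$ for each $j$. Suppose that
$$
\int\sum_jY^j\,\partial_jf\,dQ=0
$$
for all smooth functions $f$ of finitely many coordinates that are bounded with bounded derivatives. Then, for each $T>0$, there is a measure on continuous paths $\xi:[0,T]\to\mathbb R^{\mathbb N}$ with marginal $Q$ at every time. It is carried by paths with absolutely continuous coordinates that satisfy $\dot\xi=Y(\xi)$ almost everywhere.
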